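\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Int}{int}

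\title{Surface subgroups of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every one-ended cubulated hyperbolic group contains a quasiconvex surface subgroup. This answers Gromov's surface subgroup question for $C'(1/6)$ groups, for hyperbolic free-by-cyclic groups, and for hyperbolic graphs of free groups with quasiconvex edge groups of any rank. It also follows that a virtually compact special group with no surface subgroup is virtually free.
\end{abstract}

We study the following problem of Gromov.

\begin{question}\label{q:gromov}
Must a one-ended hyperbolic group have a surface subgroup?
\end{question}

By a \emph{surface subgroup} we mean a subgroup that is the fundamental group of a closed aspherical surface.

The answer is known to be positive for Coxeter groups \cite{GLR}, for closed hyperbolic 3-manifolds by the theorem of Kahn and Markovic \cite{KM}, and for many other rank-one lattices \cite{Ham}. It is also positive for random groups \cite{CW1}, for random ascending HNN extensions of free groups \cite{CW2}, and for random graphs of free groups \cite{CWi}. The result closest to ours is due to Wilton \cite{W2}, who settled the case of graphs of free groups with \emph{cyclic} edge groups.

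A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Wilton later proved that a torsion-free, one-ended, cubulated hyperbolic group is either a surface group or has a one-ended quasiconvex subgroup of infinite index \cite{W3}. Our main theorem answers Question \ref{q:gromov} for all cubulated groups.

\begin{letterthm}\label{thm:main}
A cubulated hyperbolic group that is not virtually free contains a quasiconvex surface subgroup.
\end{letterthm}

Many hyperbolic groups are known to be virtually cubulated, so the theorem applies widely. In particular, the edge groups in the theorem of \cite{W2} may have any rank, provided they are quasiconvex.

\begin{lettercor}\label{cor:examples}
A one-ended hyperbolic group $\Gamma$ contains a quasiconvex surface subgroup in each of the following cases.
\begin{enumerate}[(i)]
\item $\Gamma$ is the fundamental group of a finite graph of virtually free groups with quasiconvex edge groups.
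\item $\Gamma$ has a finite $C'(1/6)$ presentation.
\item $\Gamma=F\rtimes\Z$, with $F$ free of finite rank.
\item $\Gamma$ is a one-relator group with torsion or with negative immersions.
\end{enumerate}
\end{lettercor}

The recent preprint \cite{OA} states that every hyperbolic one-relator group is virtually compact special. Granting that result, item (iv) extends to all one-ended hyperbolic one-relator groups. Since $\Z^2$ is a surface group, there are also consequences without hyperbolicity.

\begin{lettercor}\label{cor:special}
A virtually compact special group either is virtually free or contains a surface subgroup. Every group $F\rtimes\Z$, with $F$ a non-trivial free group of finite rank, contains a surface subgroup.
\end{lettercor}

We do not settle Question \ref{q:gromov} in general. The proof needs hyperplanes and separability, and it says nothing about groups with property (T), for instance. By Theorem \ref{thm:main}, the general question is equivalent to asking whether every one-ended hyperbolic group has a one-ended cubulated hyperbolic subgroup.

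We now describe the proof. Its aim is to construct a one-ended subgroup that is a graph of free groups with cyclic edge groups, to which \cite{W2} applies.

Cutting along hyperplanes gives a non-free quasiconvex subgroup that splits as a graph of free groups with malnormal edge groups. We call such a splitting \emph{good} (Definition \ref{def:good}). The reduction to graphs of free groups is known; see \cite{Ca2}. A non-free quasiconvex subgroup is \emph{fragile} if, in suitable finite covers of its quotient graph, deleting an arbitrarily small proportion of the edges leaves only free groups (Definition \ref{def:fragile}). There are two main technical results.

\begin{letterthm}\label{thm:fragile}
Every non-free group with a good splitting has a fragile subgroup.
\end{letterthm}

\begin{letterthm}\label{thm:cyclic}
If $G$ is fragile and $\partial G$ is a Menger curve, then $G$ has a one-ended quasiconvex subgroup that is the fundamental group of a finite graph of finitely generated free groups with infinite cyclic edge groups.
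\end{letterthm}

To prove Theorem \ref{thm:fragile}, we take a minimal subgraph with non-free group in a cover of large girth. Deleting one edge makes its group free, and a sequence of collapses of free faces witnesses this. At each vertex we record the order in which the nearby collapses occur. There are only finitely many possible records, so a limit of their frequencies solves a finite system of linear equations. An integer solution gives a non-free graph of groups that carries consistent local orders everywhere. These orders may contain cycles, but Ramsey's theorem provides finite covers in which deleting a few edges breaks all of them. This use of linear equations follows \cite{Bowen,Ca1,W2}, and the local orders are in the spirit of \cite{HeW,LW}.

To prove Theorem \ref{thm:cyclic}, we repair the damage done by deleting an edge. This can be done by attaching one-ended groups along cyclic subgroups of the edge group, which we think of as \emph{demands}. The Menger curve has enough room to put the attached groups in ping-pong position. These groups are themselves fragile. Making them free therefore creates few new demands, and preserves most of the cyclic subgroups along which they can be attached, which we think of as \emph{supplies}. Since supply exceeds demand, the construction closes up.

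Section \ref{sec:cubulated} collects background and constructs good splittings. Section \ref{sec:histories} studies collapses in graphs of free groups, and Section \ref{sec:fragile} proves Theorem \ref{thm:fragile}. Section \ref{sec:ports} contains a combination theorem, and Section \ref{sec:arcs} finds one-ended subgroups near a prescribed arc in the boundary. Theorem \ref{thm:cyclic} is proved in Section \ref{sec:supply}. Theorem \ref{thm:main} and its corollaries are deduced in Section \ref{sec:surfaces}.

\section{Cubulated groups}\label{sec:cubulated}

Actions on trees are without inversions, and a subgroup is \emph{elliptic} if it fixes a vertex. A group is \emph{freely indecomposable relative to} a family of subgroups if it is elliptic in every action on a tree with trivial edge stabilizers in which the members of the family are elliptic.

\subsection{Limit sets}

Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. We fix a vertex $o$ and write $Z=\partial X=\partial G$. The limit set in $Z$ of a subgroup of $G$, or of a subset of $X$, is denoted by $\Lambda$.

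\begin{theorem}\label{thm:background}
The following hold.
\begin{enumerate}[(i)]
\item $G$ is virtually torsion-free, and its quasiconvex subgroups are separable \cite{Agol,HW}.
\item Any product of finitely many quasiconvex subgroups is closed in the profinite topology on $G$ \cite[Theorem 1.1]{Min}.
\item Every quasiconvex subgroup acts cocompactly on a convex subcomplex of $X$ \cite{Hag,SW}.
\end{enumerate}
\end{theorem}

We use the following standard facts without further comment; see \cite{Bowditch,Swe}.
\begin{itemize}
\item If $g_no\to\eta\in Z$ and $g_n^{-1}o\to\xi\in Z$, then $g_n\to\eta$ uniformly on compact subsets of $(X\cup Z)\sm\{\xi\}$.
\item If $C$ and $C'$ are quasiconvex then so is $C\cap C'$, and its limit set is $\Lambda C\cap\Lambda C'$.
\item A quasiconvex subgroup $C$ acts properly discontinuously and cocompactly on $Z\sm\Lambda C$. If $B\subseteq Z\sm\Lambda C$ is compact then $CB\cup\Lambda C$ is closed.
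\item If $G$ is torsion-free, the components of $Z$ with more than one point are the limit sets of the one-ended free factors of $G$.
\item If $G$ is one-ended then $Z$ is connected and locally connected \cite{BM,Swa2}, and hence path connected and locally path connected.
\end{itemize}

\begin{lemma}\label{lem:null}
Let $C\leq P\leq G$ with $C$ quasiconvex, let $A\subseteq Z$ be closed and $C$-invariant, and let $g_nC$ be distinct cosets in $P$. Suppose that the limit set of $\bigcup_n Cg_n^{-1}o$ meets $A$ only inside $\Lambda C$. Then a subsequence of the sets $g_nA$ converges to a point of $\Lambda P$.
\end{lemma}
\begin{proof}
Choose $g_n$ in its coset so that $o$ is a point of $Co$ nearest to $g_n^{-1}o$. After passing to a subsequence, $g_n^{-1}o\to\xi$ and $g_no\to\eta\in\Lambda P$. The ray from $o$ to $\xi$ moves away from $Co$ at unit speed, so $\xi\notin\Lambda C$. Hence $\xi\notin A$, and $g_nA\to\eta$.
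\end{proof}

\subsection{Hyperplanes}

A hyperplane $W$ bounds two closed convex half-spaces, whose limit sets cover $Z$ and meet in $\Lambda W$. The \emph{shadow} of such a half-space $\mathfrak h$ is the open set $\Lambda\mathfrak h\sm\Lambda W$. By convexity, the ray from a point of $\mathfrak h$ to a point of $\Lambda\mathfrak h$ stays in $\mathfrak h$.

\begin{lemma}\label{lem:small}
Every neighbourhood in $X\cup Z$ of a point $\xi\in Z$ contains the closure of a half-space whose shadow contains $\xi$.
\end{lemma}
\begin{proof}
The ray from $o$ to $\xi$ crosses infinitely many hyperplanes. For each of them, $\xi$ is not in the limit set of the half-space containing $o$, so it is in the shadow of the other one. The latter half-spaces are convex, contain tails of the ray, and leave every ball. They therefore converge to $\xi$.
\end{proof}

Suppose that $G'\leq G$ has finite index and that $\W$ is a $G'$-invariant set of hyperplanes. The components of $X\sm\bigcup\W$ are convex and form a locally finite family. So the stabilizer in $G'$ of a component acts cocompactly on its closure, is quasiconvex, and has the same limit set. Likewise, $\Stab(W)$ acts cocompactly on $W$.

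\subsection{Good splittings}

\begin{definition}\label{def:good}
Let $H$ be a torsion-free cubulated hyperbolic group. A \emph{good splitting} of $H$ is its action on the tree $T$ dual to an invariant family of pairwise disjoint hyperplanes, provided that the vertex stabilizers are free and that no non-trivial element fixes two distinct edges.
\end{definition}

The vertex and edge stabilizers are then quasiconvex, and hence finitely generated.

\begin{lemma}\label{lem:good}
A cubulated hyperbolic group $\Gamma$ that is not virtually free has a non-free quasiconvex subgroup with a good splitting.
\end{lemma}
\begin{proof}
There is an $r$ such that any two axes of an element of infinite order are within distance $r$. Let $W$ be a hyperplane and let $C$ be the stabilizer of one of its half-spaces. The set of $g$ with $d(W,gW)\leq r$ is a finite union of double cosets of $C$. By separability, some subgroup of finite index contains $C$ and misses the other double cosets. Hence there is a torsion-free normal subgroup $\Gamma_0$ of finite index that inverts no hyperplane, and such that distinct $\Gamma_0$-translates of any hyperplane are more than $r$ apart. The stabilizers in $\Gamma_0$ of two such translates intersect trivially.

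Let $\W_1,\dots,\W_k$ be the $\Gamma_0$-orbits of hyperplanes. The group $\Gamma_0$ is not free, whereas the components of the complement of all hyperplanes have trivial stabilizers. Choose $m$ maximal such that some component $Y$ of the complement of $\W_1\cup\dots\cup\W_m$ has non-free stabilizer $H$. Then $H$ acts cocompactly on the largest subcomplex of $Y$, which is convex, and $\W_{m+1}$ induces a good splitting of $H$.
\end{proof}

\section{Free faces and histories}\label{sec:histories}

In this section and the next, $H$ is a non-free group with a good splitting $T$. For the proof of Theorem \ref{thm:fragile} we may pass to a subgroup of finite index. By Marshall Hall's theorem and separability, we may thus assume that every edge group is a free factor of both adjacent vertex groups. We may also assume that the finite graph $\Theta=H\backslash T$ has no loops.

Let $\Delta$ be a finite graph with an immersion $\Delta\to\Theta$. It carries a pulled-back graph of groups, with vertex groups $H_v$ and edge groups $H_e$. We write $Y_\Delta$ for a corresponding graph of spaces. If $\Delta$ is connected, then $H_\Delta=\pi_1Y_\Delta$ is a subgroup of $H$ whose Bass--Serre tree $T_\Delta$ is a subtree of $T$. It acts cocompactly on the convex region of the cube complex that lies over $T_\Delta$, so it is quasiconvex.

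Call $\Delta$ \emph{dead} if every component of $Y_\Delta$ has free fundamental group, and \emph{live} otherwise. Trees are dead, because removing a leaf only removes a free group from a free product.

\subsection{States and moves}

A \emph{free factor system} in a free group of finite rank is the set of conjugates of non-trivial subgroups $F_1,\dots,F_k$, where $k\geq0$ and $F_1*\dots*F_k$ is a free factor. Its \emph{complexity} is $\sum(2\rk F_i-1)$. For any family of non-trivial subgroups, there is a smallest free factor system whose members contain them; it comes from the relative Grushko decomposition. If a free group acts freely on a tree $S$, we write $S_D$ for the minimal subtree of a non-trivial subgroup $D$.

\begin{definition}
A \emph{state} $\F$ on $\Delta$ assigns to each edge $e$ a free factor system $\F_e$ in $H_e$. The \emph{full} state has $\F_e=\{H_e\}$ whenever $H_e\neq1$. The \emph{pieces} at a vertex $v$ are the $H_v$-conjugates of the members of the systems $\F_e$, for $e$ incident at $v$. The \emph{factors} at $v$ are the members of the smallest free factor system of $H_v$ that contains the pieces.
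\end{definition}

Because the splitting is good, distinct pieces at $v$ intersect trivially, each piece is its own normalizer, and each piece \emph{belongs} to a well-defined edge at $v$.

A state defines a finite graph of groups, which may be disconnected or empty. It has a vertex for each conjugacy class of factors, and an edge for each conjugacy class in each $\F_e$. Let $Y(\F)$ be a corresponding graph of spaces. There is a natural map $Y(\F)\to Y_\Delta$, and a natural map $Y(\F')\to Y(\F)$ whenever every member of each $\F'_e$ lies in a member of $\F_e$.

\begin{definition}
Suppose that $H_v$ acts freely on a tree $S$, and that an edge $x$ of $S$ lies in $S_D$ for exactly one piece $D$ at $v$. After conjugating, $D\in\F_e$ for some edge $e$. The associated \emph{move at $(v,e)$} replaces the conjugates of $D$ in $\F_e$ by the conjugates of the non-trivial stabilizers in $D$ of the components of $S_D\sm Dx$.
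\end{definition}

A move lowers the complexity of $\F_e$. Note that the only $H_v$-translates of $x$ in $S_D$ are those in $Dx$, since $D$ is its own normalizer.

\begin{remark}\label{rem:local}
Whether a move at $(v,e)$ is available depends only on the systems on the edges at $v$. It remains available if other edges at $v$ are deleted. To find a move, it is enough to find a free action of a single factor $F$ on a tree, with an edge that lies in the minimal subtree of exactly one of the pieces contained in $F$. Indeed, this action extends to the free product $H_v$ in such a way that no other piece uses that edge.
\end{remark}

The next two lemmas are versions of a theorem of Swarup \cite{Swa1}; see also \cite{DF,Tou}.

\begin{lemma}\label{lem:collapse}
Suppose that $\F$ is obtained from the full state by moves. Then $Y(\F)\to Y_\Delta$ is $\pi_1$-injective on each component. If $\F$ is empty then $\Delta$ is dead.
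\end{lemma}
\begin{proof}
We show that $Y_\Delta$ is obtained from $Y(\F)$, up to homotopy equivalence, by adding cells of dimensions $0$ and $1$. This is clear for the full state, so consider a move from $\F$ to $\F'$. Let $F$ be the factor containing $D$. Realize its vertex space as $F\backslash S_F$, and the incident edge spaces as $D_i\backslash S_{D_i}$, where the $D_i$ represent the pieces in $F$.

The image of $x$ has exactly one preimage in these edge spaces, so it is a free face of $Y(\F)$. Collapsing it deletes one edge from the vertex space and one from an edge space. In the resulting graph of spaces, the edge groups are the new pieces, possibly together with some trivial groups. The vertex groups are free products of new factors and free groups. This space is homotopy equivalent to $Y(\F')$ with cells of dimensions $0$ and $1$ added.
\end{proof}

\begin{lemma}\label{lem:swarup}
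If $\F$ is non-empty and admits no move, then every component of $Y(\F)$ has non-free fundamental group.
\end{lemma}
\begin{proof}
Suppose that the fundamental group of a component acts freely on a tree $S$. Let $I$ be the Bass--Serre tree of that component. For an edge $\epsilon$ of $I$, let $S_\epsilon$ be the minimal subtree of its stabilizer. Choose an edge $x$ in some $S_\epsilon$.

There are finitely many orbits of pairs $(\epsilon,y)$ with $y$ an edge of $S_\epsilon$, and $x$ has trivial stabilizer. So the edges $\epsilon$ with $x\subseteq S_\epsilon$ form a finite non-empty forest in $I$. At a leaf of this forest, $x$ lies in the minimal subtree of exactly one of the pieces in the corresponding factor. By Remark \ref{rem:local}, a move is available.
\end{proof}

\subsection{Finitely many records}

A \emph{step at $(v,e)$} is a maximal non-empty sequence of moves at $(v,e)$. Single moves can be arbitrarily complicated, but the outcome of a step is controlled.

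\begin{lemma}\label{lem:finite}
Fix a vertex $v$ of $\Theta$, an incident edge $e$, and a free factor system $\F_e$. As $\Delta$ and the systems on the other edges vary, only finitely many systems arise from $\F_e$ by a step at $(v,e)$.
\end{lemma}
\begin{proof}
Let $\M$ consist of the $H_v$-conjugates of the members of $\F_e$ and of the non-trivial groups $H_f$, where $f$ ranges over the other edges of $\Theta$ at $v$. Distinct members of $\M$ intersect trivially. Fix a Cayley tree $S$ of $H_v$. There is then a $\kappa$ such that the minimal subtrees of distinct members of $\M$ never share a segment of length $\kappa$.

Let $D'$ be a piece belonging to $e$ after the step. Let $D$ be the member of $\M$ that contains it, and let $F$ be the factor that contains it after the step. We claim that
\[
D'=D\cap F~.
\]
Consider a single move, defined by an edge $x$ of some tree, and collapse all the edges of that tree outside $H_vx$. Every piece present after the move is elliptic in the resulting free splitting of $H_v$, and hence so is every new factor. Each newly created piece is the intersection of the piece it came from with a vertex stabilizer. So every piece after the move is the intersection of the piece it came from with the new factor that contains it. Since factors only shrink, the claim follows by induction.

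The graph $F\backslash S_F$ is a union of at most $3\rk H_v$ arcs whose interior vertices have valence two. Call an arc \emph{long} if its length is at least $\kappa$, and \emph{short} otherwise. If the minimal subtree of a subgroup of $F$ contains an edge of a lift of an arc, then it contains the whole lift.

Suppose that $S_{D'}$ contains a lift of a long arc. Any piece in $F$ that uses an edge of this lift must lie in $D$, by the choice of $\kappa$. It therefore lies in $D\cap F=D'$, and so equals $D'$. By Remark \ref{rem:local} another move at $(v,e)$ is available, which contradicts the maximality of the step.

Thus $S_{D'}$ lies in a component of the union of the lifts of the short arcs. The stabilizer $B\leq F$ of this component contains $D'$, so $D'=D\cap B$. Now $B$ is represented by an immersed graph with at most $3\kappa\rk H_v$ edges, so it lies in one of finitely many conjugacy classes. The conjugates of a finitely generated subgroup meet $D$ in only finitely many $D$-conjugacy classes of subgroups. Hence there are finitely many possibilities for $D'$ up to conjugacy.
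\end{proof}

\begin{definition}
A \emph{history} on $\Delta$ is a maximal sequence of steps, starting from the full state. Its \emph{record at an edge} $e$ is the sequence of systems taken by $e$, together with the endpoint at which each step on $e$ is made. Its \emph{record at a vertex} $v$ consists of the records at the incident edges, together with the order in which all the steps on those edges occur.
\end{definition}

An edge $e$ undergoes at most $2\rk H_e$ steps. By Lemma \ref{lem:finite} and induction, only finitely many records occur, among all histories on all graphs immersed in $\Theta$. By Lemmas \ref{lem:collapse} and \ref{lem:swarup}, a history ends in the empty state if and only if $\Delta$ is dead.

\section{Fragile subgroups}\label{sec:fragile}

A non-free quasiconvex subgroup $J\leq H$ fixes no vertex of $T$. It acts cocompactly on its minimal subtree $T_J$.

\begin{definition}\label{def:fragile}
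An \emph{$\varepsilon$-cut} of $J$ is a pair $(K,E)$ such that:
\begin{enumerate}[(i)]
\item $K$ is a normal subgroup of finite index in $J$ that contains the stabilizer $J_v$ of every vertex $v$ of $T_J$;
\item $E$ is a union of at most $\varepsilon[J:K]$ $K$-orbits of unoriented edges of $T_J$;
\item the stabilizer in $K$ of each component of $T_J\sm E$ is free.
\end{enumerate}
A non-free quasiconvex subgroup is \emph{fragile} if it has an $\varepsilon$-cut for every $\varepsilon>0$.
\end{definition}

\begin{lemma}\label{lem:hereditary}
A non-free quasiconvex subgroup $J'$ of a fragile group $J$ is fragile.
\end{lemma}
\begin{proof}
Let $(K,E)$ be an $\varepsilon$-cut of $J$, let $K'=K\cap J'$, and let $m$ be the number of $J'$-orbits of edges of $T_{J'}$. The group $J/K$ acts freely on the $K$-orbits of edges. So each edge lies in $gE$ for at most $\varepsilon[J:K]$ elements $gK\in J/K$. By averaging, some $gE$ contains at most $\varepsilon m[J':K']$ of the $K'$-orbits of edges of $T_{J'}$. Then $(K',gE\cap T_{J'})$ is an $\varepsilon m$-cut of $J'$.
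\end{proof}

We need a known consequence of Ramsey's theorem (cf.\ \cite{Moore}), and include its proof. For a measure $\mu$ on $N$-tuples and $I\subseteq\{1,\dots,N\}$, let $\mu_I$ be the distribution of the subtuple $\omega_I$.

\begin{lemma}\label{lem:ramsey}
For every $N$ and every $\varepsilon>0$, there is a finitely supported probability measure $\mu$ with rational weights on the strictly increasing $N$-tuples of integers, such that $\|\mu_I-\mu_{I'}\|_1<\varepsilon$ whenever $|I|=|I'|$.
\end{lemma}
\begin{proof}
Consider probability measures on increasing $N$-tuples in $\{1,\dots,M\}$. The vectors $(\mu_I-\mu_{I'})_{|I|=|I'|}$ form a compact convex set. Suppose that it misses the open $\ell^1$-ball of radius $\varepsilon$. By separation, there are functions $f_{I,I'}$ with values in $[-1,1]$ such that
\[
\sum_{|I|=|I'|}\bigl(f_{I,I'}(\omega_I)-f_{I,I'}(\omega_{I'})\bigr)\geq\varepsilon
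\]
for every increasing $N$-tuple $\omega$. Colour each increasing tuple by the values of these functions on it, rounded down to multiples of $\varepsilon/4^{N+1}$. The number of colours does not depend on $M$. If $M$ is large, Ramsey's theorem gives an $\omega$ whose subtuples of each size have a single colour. For this $\omega$ the sum is less than $\varepsilon$, a contradiction. So a suitable $\mu$ exists, and we may perturb it to be rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fragile}]
\emph{Construction of $\Delta$.} Since $H$ is not free, $\Theta$ is not a tree. Let $\Theta_n$ be a finite cover of girth at least $n$. It is live, because a torsion-free virtually free group is free. Let $\Delta_n\subseteq\Theta_n$ be a minimal live subgraph. It is connected and contains a cycle, so it has at least $n$ vertices.

Choose a history on $\Delta_n$, which we call the \emph{first} history. Its final state is non-empty and admits no move. Choose also an edge $e_n$ of $\Delta_n$, and a \emph{second} history on $\Delta_n\sm e_n$. By minimality, it ends in the empty state.

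In fact, the final state $\F$ of the first history is non-empty on every edge $e$. Otherwise $Y(\F)\to Y_{\Delta_n}$ would factor through $Y_{\Delta_n\sm e}$, which is impossible by Lemmas \ref{lem:collapse} and \ref{lem:swarup}, since $\Delta_n\sm e$ is dead.

Label each vertex of $\Delta_n$, other than the endpoints of $e_n$, by its image in $\Theta$, the image of its star, and its first and second records. Only finitely many labels $\sigma$ occur as $n$ varies. Introduce a variable $x_\sigma$ for each. For an oriented edge $f$ of $\Theta$ and a pair $\rho$ of edge records, let $x(f,\rho)$ be the sum of the $x_\sigma$ over those labels that have an outgoing edge over $f$ with records $\rho$. Consider the equations
\[
x(f,\rho)=x(\bar f,\rho)~.
\]
The numbers of vertices of $\Delta_n$ with each label satisfy these equations up to a bounded error, which comes from the two unlabelled vertices. Normalizing and passing to a limit, we obtain a non-zero, non-negative real solution. The equations have integer coefficients, so there is a non-zero, non-negative integer solution.

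Take $x_\sigma$ vertices with each label $\sigma$, and pair up their outgoing edges according to the equations. Let $\Delta$ be a component of the resulting graph. It is immersed in $\Theta$, and each of its vertices has a first and a second record, which agree across every edge. We shall show that $H_\Delta$ is fragile.

The records on $\Delta$ need not come from histories on $\Delta$. However, Remark \ref{rem:local} gives the following principle.

\begin{itemize}
\item[$(*)$] Let $B$ be a finite graph immersed in $\Delta$, and consider either the first or the second records. Suppose that the steps on the edges of $B$ have a linear order that is compatible with the order at each vertex. Then performing them in this order is a valid sequence of moves on $B$.
\end{itemize}

\emph{The graph $\Delta$ is live.} The first records end in a state $\LL$ on $\Delta$ that is non-empty and admits no move. By Lemma \ref{lem:swarup}, it suffices to show that $Y(\LL)\to Y_\Delta$ is $\pi_1$-injective on components.

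Let $\gamma$ be a loop in $Y(\LL)$ that is null-homotopic in $Y_\Delta$. Pull everything back to the universal cover of $\Delta$. The loop and its null-homotopy lift, and lie over a finite subtree $B_0$. Let $B$ be the 1-neighbourhood of $B_0$, and let $\LL_B$ be the state that $\LL$ induces on $B$.

Two linear orders that agree on the intersection of their domains extend to a linear order on the union. Adding the vertices of the tree $B$ one at a time, we see that $(*)$ applies. So $\LL_B$ is obtained from the full state by moves. Over $B_0$, the space $Y(\LL_B)$ agrees with the pullback of $Y(\LL)$, so $\gamma$ lifts to $Y(\LL_B)$. By Lemma \ref{lem:collapse} it is null-homotopic there, and hence in $Y(\LL)$.

\emph{Construction of cuts.} Let $N$ bound the number of steps in the second record at a vertex. Given $\varepsilon>0$, take $\mu$ from Lemma \ref{lem:ramsey}, with common denominator $d$. Take $d$ copies of each vertex of $\Delta$, and assign $N$-tuples to them with distribution $\mu$. At each copy, declare that the $i$th step of the second record occurs at the \emph{time} given by the $i$th entry of the tuple.

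Let $e$ be an edge with endpoints $v$ and $w$. The steps on $e$ occupy positions $I$ in the record at $v$, and positions $I'$ in the record at $w$. Since $\|\mu_I-\mu_{I'}\|_1<\varepsilon$, there is a bijection between the copies of $v$ and the copies of $w$ under which these steps receive the same times, with at most $\varepsilon d$ exceptions. These bijections define a cover $\Delta'\to\Delta$ of degree $d$. The set $E'$ of exceptional edges has at most $\varepsilon md$ elements, where $m$ is the number of edges of $\Delta$.

On $\Delta'\sm E'$, every step has a well-defined time. Ordering the steps by time, we may apply $(*)$. The result is the empty state, so $\Delta'\sm E'$ is dead by Lemma \ref{lem:collapse}.

Pass to a component of $\Delta'$ in which $E'$ has the least density, and then to a further finite cover $\Delta''$ that is regular over $\Delta$. Let $K=H_{\Delta''}$, and let $E$ be the preimage of $E'$ in the minimal subtree of $H_\Delta$. Then $(K,E)$ is an $\varepsilon m$-cut of $H_\Delta$.
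\end{proof}

\section{Ports}\label{sec:ports}

In this section, $G$ is a torsion-free cubulated hyperbolic group with boundary $Z$. We set up a version of the Klein--Maskit combination theorem \cite{Maskit} for graphs of groups.

\begin{definition}
Let $P\leq G$ be quasiconvex. A \emph{port} of $P$ is a pair $(C,A)$, where $C\leq P$ is infinite and quasiconvex, and $A\subseteq Z$ is a closed $C$-invariant set with $A\cap\Lambda P=\Lambda C$. We call $A$ the \emph{territory} of the port.

A \emph{port system} is a family of ports $(C_i,A_i)$, indexed by a $P$-set with finitely many orbits, such that $C_i$ is the stabilizer of $i$, $A_{pi}=pA_i$, and $A_i\cap A_j\subseteq\Lambda P$ whenever $i\neq j$.
\end{definition}

An invariant subfamily of a port system is a port system. A port system restricts to any subgroup $P'$ of finite index, on replacing $C_i$ by $C_i\cap P'$.

\begin{lemma}\label{lem:ports}
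Let $P$ be quasiconvex.
\begin{enumerate}[(i)]
\item In any port system, the set $B_i=\Lambda P\cup\bigcup_{j\neq i}A_j$ is closed and meets $A_i$ in $\Lambda C_i$.
\item Any port system can be enlarged to a port system $(C_i,A_i')$ with $A_i\sm\Lambda C_i\subseteq\Int A_i'$.
\item If $(C,A)$ is a port of $P$, then there is a subgroup $P'\geq C$ of finite index in $P$ such that the translates of $(C,A)$, indexed by $P'/C$, form a port system.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:null}, a sequence of territories with distinct indices accumulates only on $\Lambda P$. This gives (i).

For each orbit representative $i$, choose a compact set $D_i$ with $C_iD_i=A_i\sm\Lambda C_i$. These sets lie in $Z\sm\Lambda P$, where $P$ acts properly discontinuously. So they have compact neighbourhoods $D_i'\subseteq Z\sm\Lambda P$ such that $pD'_i$ meets $D'_j$ only if $pD_i$ meets $D_j$. For (ii), take $A_i'=C_iD_i'\cup\Lambda C_i$.

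For the same reason, in (iii) the set of $p\in P$ with $pA\cap A\not\subseteq\Lambda P$ is a finite union of double cosets of $C$. By separability, we may choose $P'\geq C$ to miss all of them except $C$.
\end{proof}

\begin{proposition}\label{prop:combination}
Let $L$ be the fundamental group of a finite connected graph of groups, with Bass--Serre tree $S$. Let $\rho:L\to G$ be a homomorphism that maps each vertex stabilizer $L_v$ isomorphically to a quasiconvex subgroup. Suppose that we are given, equivariantly, a port system for each $\rho(L_v)$, and an injective assignment of a port $(\rho(L_\epsilon),A_\epsilon)$ of this system to each oriented edge $\epsilon$ with origin $v$. Assume that:
\begin{enumerate}[(a)]
\item $A_\epsilon\cup A_{\bar\epsilon}=Z$ for every $\epsilon$;
\item every edge has an endpoint $v$ such that $A_\epsilon\cup A_{\epsilon'}\neq Z$ for any two edges $\epsilon,\epsilon'$ with origin $v$.
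\end{enumerate}
Then $\rho$ is injective, $\rho(L)$ is quasiconvex, and the unassigned ports of all the vertices form a port system for $\rho(L)$.
\end{proposition}
\begin{proof}
Write $\Lambda_v$ and $\Lambda_\epsilon$ for the limit sets of $\rho(L_v)$ and $\rho(L_\epsilon)$. Let $U_\epsilon=Z\sm A_{\bar\epsilon}$, so that $U_\epsilon\subseteq A_\epsilon\sm\Lambda_\epsilon$ by (a).

Suppose that $\epsilon$ ends at $w$. Then $\Lambda_w\subseteq U_\epsilon\cup\Lambda_\epsilon\subseteq A_\epsilon$. If $A$ is the territory of any port at $w$ other than that of $\bar\epsilon$, then $A\sm\Lambda_w\subseteq U_\epsilon$, and so $A\subseteq A_\epsilon$. By induction:
\begin{itemize}
\item[$(\dagger)$] $A_\epsilon$ contains the limit set of every vertex beyond $\epsilon$, and the territory of every unassigned port at such a vertex.
\end{itemize}

\emph{Injectivity.} If $\epsilon'\neq\bar\epsilon$ has origin $w$, then $U_{\epsilon'}\subseteq A_{\epsilon'}\sm\Lambda_w\subseteq U_\epsilon$. If $U_{\epsilon'}=U_\epsilon$ then $A_{\bar\epsilon}\cup A_{\epsilon'}=Z$. A non-trivial element of $\ker\rho$ has an axis in $S$. Along this axis the sets $U_\epsilon$ are both nested and periodic, and hence all equal. This contradicts (b).

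\emph{Quasiconvexity.} For each vertex or edge $s$ in a set of orbit representatives, let $O_s=\rho(L_s)o$, and extend this equivariantly. The sets $O_s$ are uniformly quasiconvex. The set $O_\epsilon$ lies within a bounded distance of $O_v$ when $v$ is an endpoint of $\epsilon$.

Let $B_\epsilon$ be the closed set given by Lemma \ref{lem:ports}(i) for the port of $\epsilon$. We claim that a geodesic line from $x\in B_\epsilon$ to $y\in A_\epsilon$ passes uniformly close to $O_\epsilon$. This is clear if $y\in\Lambda_\epsilon$. Otherwise, translate by $\rho(L_\epsilon)$ so that $y$ lies in a fixed compact subset of $A_\epsilon\sm\Lambda_\epsilon$. That subset is disjoint from $B_\epsilon$, so the line passes through a fixed ball. The claim follows, since there are finitely many orbits of edges.

Now let $x\in\Lambda_v$ and $y\in\Lambda_w$ be distinct, and let $\epsilon_1,\dots,\epsilon_k$ be the path from $v$ to $w$. By $(\dagger)$, we have $x\in B_{\epsilon_i}$ and $y\in A_{\epsilon_i}$ for every $i$. So a line from $x$ to $y$ contains points $p_i$ uniformly close to $O_{\epsilon_i}$. It is covered by the ray from $p_1$ to $x$, the segments $[p_i,p_{i+1}]$, and the ray from $p_k$ to $y$. Each of these is uniformly close to some vertex set $O_s$. Hence all lines with endpoints in $\bigcup_v\Lambda_v$ stay uniformly close to $\rho(L)o$. Every point of $\rho(L)o$ is uniformly close to such a line, so $\rho(L)$ is quasiconvex by thinness of polygons.

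\emph{Unassigned ports.} Let $(C_i,A_i)$ be an unassigned port at $v$. By $(\dagger)$, the closed set $B_i$ contains all the sets $\Lambda_w$, and hence contains $\Lambda\rho(L)$. It also contains the territories of all the other unassigned ports. Since $A_i\cap B_i=\Lambda C_i$, the last assertion follows.
\end{proof}

\section{One-ended subgroups near an arc}\label{sec:arcs}

In this section, $G$ is a torsion-free cubulated hyperbolic group whose boundary $Z$ is connected and has no local cut points. Wilton \cite{W3} constructs one-ended subgroups by cutting along hyperplanes that are far apart. We need the following refinement, which controls the limit set.

\begin{proposition}\label{prop:trim}
Let $u\in G$ be non-trivial, and let $A\subseteq Z$ be a closed $\gen u$-invariant set containing $\Lambda\gen u$. Suppose that there is a path $\alpha:\R\to Z\sm A$ with $\alpha(t+1)=u\alpha(t)$. Then $u$ lies in a one-ended quasiconvex subgroup $J$ with $\Lambda J\cap A=\Lambda\gen u$.
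\end{proposition}

The first step is to reroute paths around obstacles that are far apart. A similar idea appears in \cite{MS}.

\begin{lemma}\label{lem:avoid}
Let $Q\leq G$ be infinite and quasiconvex, and let $\beta$ be a path in $Z$ with endpoints in $\Lambda Q$ and interior in $Z\sm\Lambda Q$. There is an $r$ with the following property. If $g_0=1$ and the sets $g_0Qo,\dots,g_kQo$ are pairwise at distance at least $r$, then there is a path with the same endpoints as $\beta$ whose interior avoids every $g_i\Lambda Q$.
\end{lemma}
\begin{proof}
For $x\in Z\sm\Lambda Q$, choose a connected open neighbourhood $V_x\subseteq Z\sm\Lambda Q$ and a closed neighbourhood $D'_x\subseteq V_x$. The set $V_x\sm\{x\}$ is connected and locally path connected, and it contains the compact frontier of $D'_x$. So there is an open neighbourhood $D_x\subseteq D'_x$ of $x$ such that any two points of this frontier are joined by a path in $V_x\sm D_x$.

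By cocompactness and the Lebesgue number lemma, there is an $r_0$ with the following property. If $\Sigma\subseteq Z$ has at least two points, and all lines with endpoints in $\Sigma$ stay at distance at least $r_0$ from $Qo$, then $\Sigma$ lies in a $Q$-translate of some $D_x$.

Order the cosets by increasing distance $d(o,g_iQo)$, and argue by induction on $k$. Let $\Sigma=\bigcup_{i<k}g_i\Lambda Q$, and let $\beta'$ be a path with the required endpoints whose interior avoids $\Sigma$.

For $i<k$, let $p_i$ be a point of $g_iQo$ nearest to $o$. Consider the point of $[o,p_i]$ at distance $s$ from $p_i$. Its distance from $g_kQo$ is at least $r-s$ by separation, and at least $s$ by the ordering. So it is at least $r/2$. Every line with endpoints in $\Sigma$ lies uniformly close to $\bigcup_{i<k}([o,p_i]\cup g_iQo)$. If $r$ is large, independently of $k$, then these lines stay $r_0$ away from $g_kQo$.

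Hence there are translates $D\subseteq D'\subseteq V$ of some $D_x\subseteq D'_x\subseteq V_x$ such that $\Sigma\subseteq D$ and $V\cap g_k\Lambda Q=\varnothing$. The endpoints of $\beta'$ lie in $D$. If $\beta'$ stays in $D'$, we are done. Otherwise, replace the part of $\beta'$ between its first and last visits to the frontier of $D'$ by a path in $V\sm D$. The new path lies in $V$, and its interior avoids $\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trim}]
Let $\ell$ be an axis of $u$. Choose a closed metric neighbourhood $N$ of $\ell$ large enough to meet every ray asymptotic to $\ell$.

The group $\gen u$ acts cocompactly on $A\sm\Lambda\gen u$. By Lemma \ref{lem:small}, this set is covered by the shadows of finitely many $\gen u$-orbits of half-spaces, whose closures miss $N\cup\Lambda\gen u\cup\alpha(\R)$. Let $\W$ be the set of hyperplanes that bound them.

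Let $\Sigma$ be the union of the hyperplanes in $\W$ with a metric neighbourhood of $\ell$ that meets them all. Then $\Sigma$ is connected and $\gen u$-invariant. Its limit set is $\Lambda\gen u\cup\bigcup_{W\in\W}\Lambda W$, which misses $\alpha(\R)$. So $\alpha([0,1])$ is covered by the shadows of finitely many half-spaces that are disjoint from $\Sigma$. Let $\W'$ be the set of hyperplanes that bound these.

For $W'\in\W'$, and for $W$ in a finite set of representatives of the $\gen u$-orbits in $\W$, consider the sets
\[
\{g\in G: gW'\cap\Sigma\neq\varnothing\}\quad\text{and}\quad\{g\in G: gW\cap N\neq\varnothing\}~.
\]
None of them contains $1$, and all are invariant under left multiplication by $u$. By properness and cocompactness, each is a finite union of sets of the form $\gen u\,g\Stab(W_1)$ or $\gen u\Stab(W_2)\,g\Stab(W_1)$, where $W_1$ and $W_2$ are hyperplanes. By Theorem \ref{thm:background}(ii), they are all missed by some normal subgroup $G_1$ of finite index, and hence by $G_2=\gen uG_1$. Thus the hyperplanes in $G_2\W'$ miss $\Sigma$, and those in $G_2\W$ miss $N$.

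Let $Q$ be the stabilizer in $G_2$ of the component of $X\sm\bigcup G_2\W'$ that contains $\Sigma$. Then $Q$ is quasiconvex and contains $u$. Its limit set contains $\Lambda W$ for every $W\in\W$, and it misses $\alpha(\R)$. The path $\alpha$ extends to a path $\beta$ between the two points of $\Lambda\gen u$. Let $r$ be given by Lemma \ref{lem:avoid}. Since $Q$ is separable, there is a subgroup $G_3\geq Q$ of finite index in $G_2$ such that the sets $gQo$, for distinct cosets $gQ\subseteq G_3$, are at distance at least $r$.

Enumerate these cosets, starting with $Q$. Let $\beta_k$ be a path between the points of $\Lambda\gen u$ whose interior avoids the first $k$ of the sets $g\Lambda Q$. A subsequence of the images of the $\beta_k$ converges, in the Hausdorff topology, to a compact connected set $M\supseteq\Lambda\gen u$.

Let $W\in G_3\W$. Then $\Lambda W$ lies in some $g\Lambda Q$, and it misses $\Lambda\gen u$ because $W$ misses $N$. For large $k$, the path $\beta_k$ therefore avoids $\Lambda W$, and so lies in the shadow of the half-space $\mathfrak h_W$ that contains $\ell$. Hence $M\subseteq\Lambda\mathfrak h_W$. It follows that the ray from a point of $\ell$ to any point of $M$ stays in $Y=\bigcap_{W\in G_3\W}\mathfrak h_W$.

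The set $Y$ is the closure of a component of $X\sm\bigcup G_3\W$. Its stabilizer $J_0$ in $G_3$ is quasiconvex and contains $u$, and $\Lambda J_0=\Lambda Y\supseteq M$. By the choice of $\W$, we have $\Lambda J_0\cap A=\Lambda\gen u$. Finally, $M$ lies in the limit set of a one-ended free factor $J$ of $J_0$. Since $u$ preserves this component of $\Lambda J_0$, it lies in $J$.
\end{proof}

\section{Supply and demand}\label{sec:supply}

In this section we prove Theorem \ref{thm:cyclic}. Let $G$ be fragile, and suppose that $Z=\partial G$ is a Menger curve. We replace the cube complex by a convex subcomplex $X$ on which $G$ acts cocompactly, and we replace $T$ by $T_G$. Since $G$ is one-ended, the edge stabilizers $G_e$ are non-trivial.

For an oriented edge $e$, let $Z_e$ be the limit set of the half-space into which $e$ points. Then
\[
Z_e\cup Z_{\bar e}=Z\quad\text{and}\quad Z_e\cap Z_{\bar e}=\Lambda G_e~.
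\]
If two distinct edges $e$ and $f$ point away from each other, then $Z_e\cap Z_f\subseteq\Lambda G_e\cap\Lambda G_f=\varnothing$, because the splitting is good.

Let $J\leq G$ be one-ended and quasiconvex, let $K\leq J$ have finite index, and let $E$ be a $K$-invariant set of edges of $T_J$. Let $U$ be a component of $T_J\sm E$, and let $P$ be its stabilizer in $K$. The \emph{frontier edges} of $U$ are the edges of $E$ incident at $U$, oriented away from $U$. Choose a closed convex $J$-cocompact subset of $X$ that lies over $T_J$. The group $P$ acts cocompactly on the part that lies over $U$, and a ray in this subset that leaves that part must cross a frontier edge. So $P$ is quasiconvex, and
\begin{equation}\label{eq:frontier}
\Lambda P\subseteq\bigcap_e Z_{\bar e}~,\qquad \Lambda J\subseteq\Lambda P\cup\bigcup_e Z_e~,
\end{equation}
where $e$ ranges over the frontier edges. This applies in particular when $U$ is a single vertex $v$ and $P=J_v$.

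\subsection{Demand ports}

We use two facts about the Menger curve. By Anderson's theorem \cite{And}, it is the only compact, connected, locally connected, one-dimensional metrizable space with no local cut points and no non-empty planar open subsets. Moreover, every map from a circle to the Menger curve is a uniform limit of embeddings \cite{Bes}.

Let $e$ be an oriented edge, and let $\Omega$ be a component of the open set $Z_e\sm\Lambda G_e$. Components are open, and $G_e$ acts cocompactly on $Z\sm\Lambda G_e$. So there are finitely many $G_e$-orbits of such components, and the stabilizer $D_\Omega\leq G_e$ acts freely, properly discontinuously and cocompactly on $\Omega$. It follows that $D_\Omega$ is a finitely generated free group, that it is quasiconvex, and that the frontier of $\Omega$ lies in $\Lambda D_\Omega$. In particular, $D_\Omega\neq1$.

\begin{lemma}\label{lem:demand}
The groups $G_e$ have port systems, chosen $G$-equivariantly for all oriented edges $e$, with the following properties.
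\begin{enumerate}[(i)]
\item Each port has the form $(\gen u,N)$ with $N\subseteq Z_e$, and there is a path $\alpha:\R\to\Int N\sm\Lambda\gen u$ with $\alpha(t+1)=u\alpha(t)$.
\item If $Q\leq G_e$ has finite index and $\Omega$ is a component of $Z_e\sm\Lambda G_e$, then $Q\cap D_\Omega$ is freely indecomposable relative to those stabilizers in $Q$ of ports that it contains.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat one $e$ from each $G$-orbit. Take one component $\Omega$ from each $G_e$-orbit. Identify $D_\Omega$ with the fundamental group of a compact non-orientable surface with one boundary component, and let $u$ represent the boundary. Finite covers of this surface are freely indecomposable relative to their boundaries. So (ii) holds as long as the translates of these groups $\gen u$ are the stabilizers of the ports.

By Anderson's theorem, $D_\Omega\backslash\Omega$ is a Menger curve. A path in $\Omega$ from a point $x$ to $ux$ projects to a loop in this quotient. Approximate the loop by an embedded one. If the approximation is close enough, it lifts to a path $\alpha:\R\to\Omega$ with $\alpha(t+1)=u\alpha(t)$. Since the loop is embedded, the translates of $\alpha(\R)$ by distinct cosets in $G_e/\gen u$ are disjoint.

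Hence the translates of the pairs $(\gen u,\alpha(\R)\cup\Lambda\gen u)$ form a port system for $G_e$. Enlarge it using Lemma \ref{lem:ports}(ii), and intersect the new territories with $Z_e$.
\end{proof}

We call these the \emph{demand ports}. Let $(\gen{u_i},N_i)$, for $1\leq i\leq n$, represent their $G$-orbits. We call $i$ the \emph{type} of any translate of the $i$th port.

\subsection{Supply ports}

Let $A_i=(Z\sm\Int N_i)\cup\Lambda\gen{u_i}$, so that $A_i\cup N_i=Z$. By Proposition \ref{prop:trim} and Lemma \ref{lem:ports}(iii), there is a one-ended quasiconvex subgroup $J_i\ni u_i$ for which the translates of $(\gen{u_i},A_i)$, indexed by $J_i/\gen{u_i}$, form a port system. Any $G$-translate of $(\gen{u_i},A_i)$ is called a \emph{supply port of type $i$}.

Fix $i$, and write $J=J_i$. The stabilizers $J_e$ of the edges of $T_J$ are infinite, because $J$ is one-ended. For each vertex $v$ of $T_J$, the pairs $(J_e,Z_e)$, where $e$ ranges over the edges of $T_J$ with origin $v$, form a port system for $J_v$. Using Lemma \ref{lem:ports}(ii), enlarge these systems $J$-equivariantly to ports $(J_e,V_e)$ with $Z_e\sm\Lambda J_e\subseteq\Int V_e$.

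\begin{lemma}\label{lem:V}
The sets $V_e$ have the following properties.
\begin{enumerate}[(i)]
\item If distinct edges $e$ and $f$ point away from each other then $V_e\cap V_f=\varnothing$.
\item $V_e\cap\Lambda J\cap Z_{\bar e}=\Lambda J_e$.
\item Given a vertex $v_0$ of $T_J$ and a compact set $B\subseteq Z\sm\Lambda J$, only finitely many edges $e$ pointing away from $v_0$ have $V_e\cap B\neq\varnothing$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $e$ and $f$ have the same origin, then $V_e\cap V_f\subseteq\Lambda J_e\cap\Lambda J_f=\varnothing$. So if $f_1,f_2$ is a reduced path, then $V_{f_2}$ misses $V_{\bar f_1}\supseteq Z_{\bar f_1}$, and hence $V_{f_2}\subseteq Z_{f_1}\subseteq V_{f_1}$. Item (i) follows by induction on the distance.

Let $v$ be the origin of $e$. The set $V_e$ misses $Z_f$ for the other edges $f$ with origin $v$, and it meets $\Lambda J_v$ in $\Lambda J_e$. By \eqref{eq:frontier}, $V_e\cap\Lambda J\subseteq Z_e$. This gives (ii).

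For (iii), suppose that the edges $g_ke$ are distinct and point away from $v_0$, where $g_k\in J$. The vertices in $J_eg_k^{-1}v_0$ all lie behind $e$. So the limit set of $\bigcup_kJ_eg_k^{-1}o$ lies in $\Lambda J\cap Z_{\bar e}$. By (ii) and Lemma \ref{lem:null}, a subsequence of $g_kV_e$ converges to a point of $\Lambda J$, and so eventually misses $B$. Since there are finitely many $J$-orbits of edges, (iii) follows.
\end{proof}

Let $V_e^*=(Z\sm\Int V_e)\cup\Lambda J_e$. Then $V_e\cup V_e^*=Z$ and $V_e^*\cap Z_e=\Lambda J_e$, so $(J_e,V_e^*)$ is a port of $G_e$. By Lemma \ref{lem:ports}(iii) and Marshall Hall's theorem, there are subgroups $Q_e\leq G_e$ of finite index, chosen $J$-equivariantly, such that:
\begin{itemize}
\item $J_e$ is a free factor of $Q_e$;
\item the $Q_e$-translates of $(J_e,V_e^*)$ and the demand ports of $e$ together form a port system for $Q_e$.
\end{itemize}
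For the second item, note that the demand territories lie in $Z_e$, while the translates of $V_e^*$ meet $Z_e$ only in $\Lambda G_e$.

Finally, we arrange that all ports of a given type have conjugate stabilizers. As $i$ varies, we have chosen finitely many groups $Q_e$ up to conjugacy. By separability, there is a normal subgroup $G_0$ of finite index in $G$ with $G_0\cap G_e\leq Q_e$ for all of them. Replace each $J_i$, $Q_e$ and $\gen{u_i}$ by its intersection with $G_0$. Limit sets and minimal subtrees are unchanged, and all the properties above persist; for free factors this is Kurosh's theorem. Now $Q_e=G_0\cap G_e$, so every demand port of $Q_e$ is a $G$-translate of one of the new pairs $(\gen{u_j},N_j)$.

\subsection{Free groups with a surplus}

\begin{proposition}\label{prop:surplus}
For each $i$, there is a non-cyclic free quasiconvex subgroup $R_i\leq G$, with a port system that consists of demand ports and of supply ports of type $i$, such that:
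\begin{enumerate}[(i)]
\item $R_i$ is freely indecomposable relative to the stabilizers of its demand ports;
\item the number of orbits of supply ports is positive, and is at least $n$ times the number of orbits of demand ports.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $J$, $u$ and $A$ for $J_i$, $u_i$ and $A_i$. Since $u$ is elliptic in $T$, it fixes a vertex $v_0$ of $T_J$. Let $q$ bound the number of $Q_e$-orbits of demand ports of $Q_e$, as $e$ ranges over the oriented edges of $T_J$.

The set $A\sm\Lambda\gen u$ is $\gen u$-cocompact and misses $\Lambda J$. By Lemma \ref{lem:V}(iii), there is a set $\B$ of edges of $T_J$, consisting of finitely many $\gen u$-orbits, that contains every edge $e$ pointing away from $v_0$ for which $V_e$ meets $A\sm\Lambda\gen u$. Enlarge $\B$ so that it also contains the path from $v_0$ to $g_0v_0$, for some $g_0\in J$ that does not commute with $u$. Let $b$ be the number of $\gen u$-orbits in $\B$.

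\emph{Cutting.} By Lemma \ref{lem:hereditary}, $J$ has an $\varepsilon$-cut $(K,E)$ for every $\varepsilon>0$. Let $d=[J:K]$. The group $K$ contains every $J$-conjugate of $u$, so the supply ports $g\gen u\in J/\gen u$ fall into $d$ orbits under $K$.

Call the port $g\gen u$ \emph{spoiled} if $g\B$ meets $E$. For a fixed edge $f$, we have $gf\in E$ for at most $\varepsilon d$ cosets $Kg$, and $gu^kf$ lies in the same $K$-orbit as $gf$. So at most $b\varepsilon d$ orbits of supply ports are spoiled.

For a component $U$ of $T_J\sm E$ with stabilizer $P\leq K$, let $s(U)$ be the number of $P$-orbits of unspoiled ports $g\gen u$ with $gv_0\in U$. Let $t(U)$ be the number of $P$-orbits of frontier edges. Summing over the $K$-orbits of components gives
\[
\sum s(U)\geq(1-b\varepsilon)d\quad\text{and}\quad\sum t(U)\leq2\varepsilon d~.
\]
If $\varepsilon$ is small enough, some $U$ therefore has $s(U)>nq\,t(U)$. Fix such a $U$.

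Its stabilizer $P$ is free and quasiconvex. It contains $J_e$ for each frontier edge $e$. For each unspoiled port $g\gen u$ with $gv_0\in U$, it contains the conjugates of $u$ by $g$ and by $gg_0$, so it is not cyclic.

These unspoiled supply ports, together with the ports $(J_e,V_e)$ of the frontier edges, form a port system for $P$. Indeed, $V_e\cap\Lambda P=\Lambda J_e$ by \eqref{eq:frontier} and Lemma \ref{lem:V}(ii), and the sets $V_e$ are pairwise disjoint by Lemma \ref{lem:V}(i). A supply territory $gA$ meets $\Lambda J$, and the other supply territories, only inside $g\Lambda\gen u\subseteq\Lambda P$. Finally, a frontier edge $e$ points away from $gv_0$ and does not lie in $g\B$, so $V_e\cap gA\subseteq g\Lambda\gen u$.

\emph{Attaching the demands.} For one frontier edge $e$ in each $P$-orbit, amalgamate $Q_e$ with $P$ along $J_e$. The resulting group $\widehat P$ is free, since $J_e$ is a free factor of $Q_e$.

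Apply Proposition \ref{prop:combination} to the natural map $\widehat P\to G$, assigning the territories $V_e$ and $V_e^*$ to the two orientations of the edge with group $J_e$. Hypothesis (a) holds by the definition of $V_e^*$. Hypothesis (b) holds at the vertex $P$, since two disjoint non-empty closed sets cannot cover $Z$. So $\widehat P$ is a quasiconvex subgroup of $G$. It has a port system with $s(U)$ orbits of supply ports and at most $q\,t(U)$ orbits of demand ports.

\emph{Indecomposability.} Let $\widehat P$ act on a tree with trivial edge stabilizers, in such a way that the stabilizers of its demand ports are elliptic. We claim that $P$ is elliptic.

Let $e$ be a frontier edge, and let $\Omega$ be a component of $Z_e\sm\Lambda G_e$. By Lemma \ref{lem:demand}(ii), $Q_e\cap D_\Omega$ is elliptic. Hence so is its subgroup $P\cap D_\Omega=J_e\cap D_\Omega$.

Suppose that $P$ is not elliptic. An edge of its minimal subtree then divides the ends of $P$ into two non-empty open sets. This gives a non-constant continuous function $\phi:\Lambda P\to\{0,1\}$ that is constant on the limit set of every finitely generated elliptic subgroup. In particular, $\phi$ is constant on each set $\Lambda P\cap\Lambda D_\Omega$.

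Since $J$ is one-ended, there is a path $\gamma:[0,1]\to\Lambda J$ between two points of $\Lambda P$ at which $\phi$ differs. By \eqref{eq:frontier}, and because $\Lambda J\cap\Lambda G_e\subseteq\Lambda P$, the set $\Lambda J\sm\Lambda P$ is covered by the components $\Omega$ above. These are pairwise disjoint open sets that miss $\Lambda P$. So each interval complementary to $\gamma^{-1}(\Lambda P)$ maps into a single $\Omega$, and its endpoints map into $\Lambda P\cap\Lambda D_\Omega$. Thus $\phi\circ\gamma$ takes the same value at the two ends of each such interval. It therefore extends to a non-constant continuous function $[0,1]\to\{0,1\}$, which is absurd. This proves the claim.

By the claim, $P$ lies in a factor $R_i$ of the Grushko decomposition of $\widehat P$ relative to the stabilizers of the demand ports. This factor is non-cyclic, free and quasiconvex, and it satisfies (i). Give it those ports of $\widehat P$ whose stabilizers it contains. Since $R_i$ is malnormal in $\widehat P$, each $\widehat P$-orbit of ports contributes at most one $R_i$-orbit. Every orbit of supply ports does contribute, because $P\leq R_i$. This proves (ii).
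\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
Let $s_i$ be the number of orbits of supply ports of $R_i$, and let $s=\prod_is_i$. Take $s/s_i$ copies of each $R_i$. This collection has exactly $s$ orbits of supply ports of each type, and at most $s$ orbits of demand ports in total. So we can match every orbit of demand ports with an orbit of supply ports of the same type, using each orbit of supply ports at most once.

Form a graph of groups whose vertex groups are the copies of the $R_i$, with an edge for each matched pair. Suppose that a pair is represented by the port $g(\gen{u_j},N_j)$ of $R$ and the port $h(\gen{u_j},A_j)$ of $R'$. The edge group is then $\gen{u_j}$, embedded in $R$ by conjugation by $g$ and in $R'$ by conjugation by $h$. The inclusions of the vertex groups, together with the elements $gh^{-1}$ on the edges, define a homomorphism from the fundamental groupoid to $G$. Let $L$ be the fundamental group of a component, and let $\rho:L\to G$ be the resulting homomorphism.

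The two orientations of each edge of the Bass--Serre tree are assigned territories $kN_j$ and $kA_j$, for some $k\in G$, and these cover $Z$. At each vertex, two territories contain at most four points of the infinite limit set of the vertex group, so they do not cover $Z$. By Proposition \ref{prop:combination}, $\rho$ embeds $L$ as a quasiconvex subgroup of $G$.

Every demand port has been matched. So each vertex group is non-cyclic and freely indecomposable relative to its incident edge groups, which are infinite cyclic. By Wilton's form of Shenitzer's theorem \cite[Theorem 18]{W1}, a finite graph of finitely generated groups with these properties has one-ended fundamental group. Thus $L$ is one-ended.
\end{proof}

\section{Surface subgroups}\label{sec:surfaces}

To finish, we combine Theorems \ref{thm:fragile} and \ref{thm:cyclic} with the following results. The second part of the first one relies on the strong accessibility theorem of Louder and Touikan \cite{LT}.

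\begin{theorem}[Wilton {\cite[Theorem A and Corollary B]{W2}}]\label{thm:wilton}
Let $\Gamma$ be a torsion-free one-ended hyperbolic group.
\begin{enumerate}[(i)]
\item If $\Gamma$ is the fundamental group of a finite graph of free groups with cyclic edge groups, then it has a quasiconvex surface subgroup.
\item In general, $\Gamma$ has either a quasiconvex surface subgroup, or an infinite quasiconvex subgroup that does not split over a trivial or cyclic group.
\end{enumerate}
\end{theorem}

\begin{theorem}[Kapovich--Kleiner \cite{KK}]\label{thm:KK}
Let $G$ be a torsion-free hyperbolic group with one-dimensional boundary that does not split over a trivial or cyclic group. Then $\partial G$ is a Menger curve or a Sierpi\'nski carpet. In the second case, the stabilizers of the peripheral circles are quasiconvex surface subgroups.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
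A quasiconvex subgroup of a quasiconvex subgroup is quasiconvex, so we may pass to such subgroups freely. By Lemma \ref{lem:good} and Theorem \ref{thm:fragile}, the given group has a fragile subgroup. This is torsion-free and not free, so it has a one-ended free factor.

By Theorem \ref{thm:wilton}(ii), we may assume that this factor has an infinite quasiconvex subgroup $G$ that does not split over a trivial or cyclic group. Then $G$ is one-ended, and it is fragile by Lemma \ref{lem:hereditary}. As a non-free graph of free groups, it has cohomological dimension two, so $\partial G$ is one-dimensional \cite{BM}.

By Theorem \ref{thm:KK}, we may assume that $\partial G$ is a Menger curve. Theorem \ref{thm:cyclic} now provides a one-ended quasiconvex subgroup of $G$, which is hyperbolic and is a graph of free groups with cyclic edge groups. It has a quasiconvex surface subgroup by Theorem \ref{thm:wilton}(i).
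\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
By Theorem \ref{thm:main}, it is enough to know that $\Gamma$ has a cubulated subgroup of finite index. In case (i), this follows from Wise's theorem that hyperbolic groups with a virtual quasiconvex hierarchy are virtually compact special \cite{Wi2}. In case (ii) it is proved in \cite{Wi1}, and in case (iii) it is proved in \cite{HaW}. In case (iv), the group is virtually compact special by \cite{Wi2} if it has torsion, and by \cite{Lin} if it has negative immersions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:special}]
A virtually compact special group that is not hyperbolic contains $\Z^2$ \cite[Corollary 4]{CH}; see also \cite{W3}. If it is hyperbolic and not virtually free, then Theorem \ref{thm:main} applies to a subgroup of finite index.

Similarly, $F\rtimes\Z$ contains $\Z^2$ unless it is hyperbolic \cite{Bri}. If it is hyperbolic then it is cubulated \cite{HaW}. It is not virtually free, because it has an infinite, finitely generated normal subgroup of infinite index. So Theorem \ref{thm:main} applies again.
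\end{proof}

\end{document}
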